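\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nr}[1]{\left\|#1\right\|}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}

\title{Total Variation, Uniqueness and Non Uniqueness\\
for Balance Laws with a Singular Non Local Source}
\author{Claude}
\date{Autonomous unpublished manuscript}

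\begin{document}
\maketitle

\begin{abstract}
\noindent We study $\pt_t u+\dv f(u)=K*u+F$, where $K$ is a Calder\'on--Zygmund kernel. Entropy solutions with $L^2$ data exist, are unique and depend H\"older continuously on data, source and kernel, in any dimension for a Lipschitz flow and in one dimension for a uniformly convex flow. In the latter case, with $F=0$, their total variation is locally bounded at all positive times. This settles uniqueness and $BV$ regularity for the Burgers--Hilbert equation. For Whitham's equation, whose source has order $1/2$, we construct global entropy solutions for all $L^2$ data, and we exhibit a force, bounded in $W^{1,1}$, for which uniqueness fails. The same happens at every order in $]0,1/2]$.

\smallskip
\noindent\textit{Mathematics Subject Classification:} 35L65, 35B65, 35A02, 35Q35.
\end{abstract}

\section{Introduction}

Scalar balance laws with a source of convolution type,
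\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
\pt_t u+\dv f(u)=K*u+F(t,x), & (t,x)\in\,]0,T[\,\times\R^N,\\
u(0,x)=u_o(x), & x\in\R^N,
\end{array}\right.
\end{equation}
are covered by Kru\v zkov's $L^1$ theory \cite{Kru} as long as $K$ is integrable. Colombo, Mercier and Rosini \cite{CMR} proved total variation and stability estimates for general balance laws, and deduced the well posedness of \eqref{eq:main} for $K\in W^{2,1}$, a model of a radiating gas. Their bounds grow like $\exp(C\nr{K}_1t)$. The kernels that describe dispersive waves, however, are often not integrable. We ask how far the two estimates survive for such kernels.

The basic example of order zero is the Burgers--Hilbert equation $\pt_tu+\pt_x(u^2/2)=Hu$, where $H$ is the Hilbert transform. It models waves on a vorticity discontinuity \cite{BH}. Bressan and Nguyen \cite{BN} constructed global entropy solutions for $L^2$ data and showed that they are bounded for $t>0$. They proved uniqueness for periodic solutions whose total variation is assumed to stay bounded. Piecewise smooth solutions and their stability are treated in \cite{BZ,KV}. Recently, Ftaka and Nguyen \cite{FN} extended existence to convex flows and other singular kernels, with fractional $BV$ bounds; their uniqueness result again concerns periodic solutions of locally bounded variation. To our knowledge, both uniqueness for general data and the bound on the total variation have remained open. Theorems~\ref{th:tv} and~\ref{th:stab} prove both.

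The basic example of positive order is Whitham's equation for water waves \cite{Whi}. Its smooth solutions can break \cite{Hur}, and its highest waves have a cusp of order $1/2$ \cite{EW}. Entropy solutions of related equations with integrable $K$, together with one sided H\"older bounds, are obtained in \cite{MX}. For Whitham's kernel we know of no global theory of entropy solutions; see \cite{LPS} for the context. Theorem~\ref{th:whit} provides global entropy solutions and an Ole\u\i nik type estimate with any exponent below $1/2$. Theorem~\ref{th:non} shows that, in the presence of a force, the entropy condition no longer gives uniqueness, however small the positive order of the source is.

The stability estimate is an Osgood argument in the manner of Yudovich \cite{Yud}. A logarithmic inequality also appears in \cite{BN}, where it involves the total variation; ours involves only the $L^2$ norm. The bound on the total variation needs a different idea, since the variation produced by the source, $\nr{K*\pt_xu}_1$, is in general infinite in the presence of a shock. But what is produced close to a shock is soon absorbed by it. We therefore measure $K*\pt_xu$ only on the characteristics that survive until the time of observation. There $u$ obeys a two sided estimate, reminiscent of Mather's graph theorem \cite{Mat}, and this makes the singular integral integrable.

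The definitions and the two estimates are stated in Section~\ref{sec:main}. Whitham's equation is the subject of Section~\ref{sec:whit}. The estimates are proved in Sections~\ref{sec:tv} and~\ref{sec:stab}; the latter is independent of the former.

\section{Notation and Main Results}\label{sec:main}

We write $\nr{\cdot}_p$ for the $L^p$ norm in $x$, and $I$ for an arbitrary real interval of length $1$. The constant $C$ may change from line to line. We set
\[
\omega(x)=(1+|x|)^{-3N/4},\qquad \nr{w}_\omega=\int_{\R^N}|w|\,\omega\dd x,\qquad
\delta_h^2w(x)=w(x+h)+w(x-h)-2w(x).
\]
Since $\omega\in L^2$, we have $\nr{w}_\omega\le C\nr{w}_2$.

\begin{definition}\label{def:sol}
Let $u_o\in L^2$ and $G\in L^\infty(0,T;L^2)$. An entropy solution to $\pt_tu+\dv f(u)=G$ with datum $u_o$ is a function $u\in L^\infty(0,T;L^2)\cap C([0,T];L^1_\loc)$ such that $u(0)=u_o$ and
\begin{equation}\label{eq:ent}
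\pt_t\eta(u)+\dv q(u)\le\eta'(u)\,G
\end{equation}
in distributions, for every convex $\eta\in C^2$ with $\eta''$ compactly supported and $q'=\eta'f'$. An entropy solution to \eqref{eq:main} corresponds to $G=K*u+F$.
\end{definition}

This is equivalent to Kru\v zkov's inequalities for $\eta=|u-a|$, $a\in\R$, so the solutions of \cite{BN} are included. Our assumptions are the following.
\begin{description}
\item[(H1)] $f\in C^1(\R;\R^N)$ and $f'$ is bounded.
\item[(H2)] $N=1$, $f\in C^3(\R)$ and $1/c\le f''\le c$ for some $c\ge1$.
\item[(K)] $K$ is a real tempered distribution with $\|\hat K\|_\infty\le k$. Away from the origin it is a $C^1$ function, and $|K(x)|+|x|\,|\nabla K(x)|\le k|x|^{-N}$.
\end{description}
The Hilbert and Riesz transforms satisfy \textbf{(K)}.

Under \textbf{(H2)}, we call an entropy solution \emph{regular} if it is bounded on $[t_o,T]\times\R$ for every $t_o>0$, and $G$, $\pt_xG$, $\pt_x^2G$ are continuous and bounded. We recall the classical Lax--Ole\u\i nik theory, see \cite[Chapter~6]{CS} and \cite[Chapter~11]{Daf}. Here $f^*$ is the Legendre transform of $f$.

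\begin{proposition}\label{pr:LO}
Let $u$ be regular. There are functions $U,g$ with $\pt_xU=u$ and $\pt_xg=G$, such that $U(t)$ is semiconcave for $t>0$ and, for every Lipschitz curve $\gamma$ and $0<t_1<t_2$,
\begin{equation}\label{eq:LO}
U(t_2,\gamma(t_2))\le U(t_1,\gamma(t_1))+\int_{t_1}^{t_2}\big(f^*(\dot\gamma)+g(t,\gamma)\big)\dd t.
\end{equation}
Call $\gamma$ a characteristic on $]0,t^*]$ if equality holds whenever $t_2\le t^*$. Then:
\begin{enumerate}
\item The solution to $\dot\gamma=f'(p)$, $\dot p=G(t,\gamma)$ with $\gamma(t^*)=x$, $p(t^*)=u(t^*,x-)$ is a characteristic on $]0,t^*]$.
\item Every characteristic on $]0,t^*]$ solves this system of ordinary differential equations. For $t<t^*$, $u(t)$ is continuous at $\gamma(t)$ and $p(t)=u(t,\gamma(t))$.
\item Distinct characteristics on $]0,t^*]$ do not meet before $t^*$.
\end{enumerate}
\end{proposition}

For $t<t^*$, the closed set of \emph{surviving points} is
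\[
E(t,t^*)=\{\gamma(t)\colon\gamma\text{ is a characteristic on }]0,t^*]\}.
\]
We put $\cD_h=\sup_{0<h'\le h}|\delta^2_{h'}g|$ and record three consequences.

\begin{lemma}\label{le:sec}
Let $u$ be regular, $\gamma$ a characteristic on $]0,t^*]$, $t\le t^*$ and $x=\gamma(t)$. Then
\begin{align}
\delta_h^2U(t,x)&\le\frac{ch^2}{\sigma}+\int_{t-\sigma}^t\cD_h(t',\gamma(t'))\dd t' &&\text{for }0<\sigma<t,\label{eq:up}\\
-\delta_h^2U(t,x)&\le\frac{ch^2}{\sigma}+\int_t^{t+\sigma}\cD_h(t',\gamma(t'))\dd t' &&\text{for }0<\sigma\le t^*-t.\label{eq:low}
\end{align}
If $\delta_h^2U(t)\le h\,\varpi(h)$ on $\R$ for all $h\in\,]0,1]$, where $\varpi(h)=a_1h+a_2h^b$ with $a_1,a_2,b>0$, then for these $h$
\begin{equation}\label{eq:one}
u(t,x+h)-u(t,x)\le C_b\,\varpi(h),\qquad
\nr{u(t)}_\infty\le h^{-1/2}\nr{u(t)}_2+C_b\,\varpi(h).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:LO} to the two curves $\gamma(t')\pm h(1-|t'-t|/\sigma)$, on $[t-\sigma,t]$ or on $[t,t+\sigma]$. Add, subtract twice the equality for $\gamma$, and use $(f^*)''\le c$. This gives \eqref{eq:up} and \eqref{eq:low}.

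The average of $u$ on $[x,x+h]$ exceeds its average on the left half by $h^{-1}\delta^2_{h/2}U(x+h/2)$, and falls short of its average on the right half by the same amount. Halving repeatedly,
\[
u(x+h)-C_b\varpi(h)\le\frac1h\int_x^{x+h}u\le u(x)+C_b\varpi(h),
\]
which yields \eqref{eq:one}.
\end{proof}

\subsection{Estimate on the Total Variation}

The solution in the next statement exists and is unique by Theorem~\ref{th:stab}.

\begin{theorem}\label{th:tv}
Assume \textbf{(H2)} and \textbf{(K)}, and let $F=0$, $u_o\in L^2(\R)$. The entropy solution to \eqref{eq:main} belongs to $BV_\loc$ for every $t\in\,]0,T]$. On every open interval $I$ of length $1$,
\begin{equation}\label{eq:tv}
\tv(u(t);I)\le\frac Ct,\qquad
\big(\pt_xu(t)-\lambda\big)^+(I)\le\frac{C}{\sqrt{\lambda t}}\quad\text{for }\lambda\ge\frac{2c}t,
\end{equation}
where $C$ depends only on $T$, $c$, $f'(0)$, $k$ and $\nr{u_o}_2$.
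\end{theorem}

A few comments on \eqref{eq:tv}:
\begin{enumerate}
\item The rate $1/t$ is attained already for $K=0$, by fine sawtooth waves.
\item The second inequality replaces Ole\u\i nik's estimate. It shows that the positive part of $\pt_xu(t)$ is a function in $L^p_\loc$ for all $p<3/2$.
\item Convexity cannot be dropped, even for $BV$ data. The solution to $\pt_tu=Hu$ is $u_o\cos t+Hu_o\sin t$, which is unbounded for $u_o=\mathbf 1_{[0,1]}$ and $0<t<\pi$.
\item For the Burgers--Hilbert equation the $L^2$ norm does not increase. Hence $\tv(u(t);I)\le C(1+1/t)$ for all $t>0$, with $C$ depending only on $\nr{u_o}_2$.
\end{enumerate}

\subsection{Stability with Respect to Data, Source and Kernel}

\begin{theorem}\label{th:stab}
Assume \textbf{(K)} and either \textbf{(H1)} or \textbf{(H2)}. For all $u_o\in L^2$ and $F\in L^\infty(0,T;L^2)$, problem \eqref{eq:main} has exactly one entropy solution $u$. It satisfies
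\[
\nr{u(t)}_2\le e^{kt}\Big(\nr{u_o}_2+\int_0^t\nr{F}_2\Big),
\]
and $\nr{u(t)}_2\le\nr{u_o}_2$ if $K$ is odd and $F=0$. Under \textbf{(H2)}, also $\nr{u(t)}_\infty\le Ct^{-1/3}$.

Let $v$ be the solution corresponding to $v_o,\tilde F,\tilde K$, which satisfy the same assumptions. Then
\begin{equation}\label{eq:stab}
\nr{u(t)-v(t)}_\omega\le C\left(\nr{u_o-v_o}_\omega+\int_0^T\big(\|F-\tilde F\|_\omega+\|(K-\tilde K)*v\|_\omega\big)\dd t'\right)^{\exp(-\kappa t)}.
\end{equation}
Here $\kappa$ depends only on $N$ and $k$. The constant $C$ depends also on $T$, on the bounds for $f$, and on the norms of the data in $L^2$ and of the forces in $L^\infty(0,T;L^2)$.
\end{theorem}

No periodicity and no bound on the variation are required. The exponent cannot be $1$ in general, as $\pt_tu=Hu$ shows, since $H$ is unbounded for the norm $\nr\cdot_\omega$. Note also that, under \textbf{(H2)}, the solution is regular when $F=0$ and $K$ belongs to all the Sobolev spaces $H^m$.

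\section{Application to Whitham's Equation}\label{sec:whit}

Fix $s\in[1/2,1[$, put $\alpha=1-s$, and consider
\begin{equation}\label{eq:W}
\pt_tu+\pt_x(u^2/2)+\pt_xW*u=F,\qquad \hat W(\xi)=\Big(\frac{\tanh\xi}{\xi}\Big)^{s}.
\end{equation}
The non local term has order $\alpha\in\,]0,1/2]$, and Whitham's equation is the case $s=\alpha=1/2$. Entropy solutions are defined as in Definition~\ref{def:sol}, with $G=F-\pt_xW*u$ and the further requirement $u\in L^2_\loc(]0,T[;H^{1/4}_\loc)$. Then $\eta'(u)\,G$ is well defined by the duality between $H^{1/4}$ and $H^{-1/4}$.

\begin{theorem}\label{th:whit}
Let $F=0$ and $u_o\in L^2(\R)$. Equation \eqref{eq:W} has an entropy solution with datum $u_o$, defined for all $t\ge0$, such that
\[
\nr{u(t)}_2\le\nr{u_o}_2,\qquad\nr{u(t)}_\infty\le C(1+t^{-1/3}).
\]
Moreover, for all $\beta<s$ and $t_o>0$ there is $C$ such that
\begin{equation}\label{eq:ole}
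u(t,x+h)-u(t,x)\le Ch^\beta\qquad\text{for }t\ge t_o,\ 0<h\le1\text{ and a.e. }x.
\end{equation}
\end{theorem}

For Whitham's equation the limiting exponent is $1/2$, that of the crest of the highest wave \cite{EW}.

\begin{theorem}\label{th:non}
There are $T>0$ and $F\in L^\infty(0,T;W^{1,1}(\R))$ for which \eqref{eq:W} has two distinct entropy solutions with zero initial datum. Both are bounded, belong to $C([0,T];L^2)$, and are of class $C^1$ for $t>0$.
\end{theorem}

This force is admissible in Theorem~\ref{th:stab}, so uniqueness holds at order zero and fails just above it. We do not know whether it fails also for $F=0$.

\begin{proof}[Proof of Theorem~\ref{th:whit}]
Let $\rho_\eps$ be an even mollifier and $W_\eps=W*\rho_\eps$. The symbols $\hat W_\eps$ are bounded in the class $S^{-s}$, so that $|W_\eps(x)|+x^2|W_\eps''(x)|\le C|x|^{s-1}$ uniformly in $\eps$. Splitting at $|y|=2h$ gives
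\begin{equation}\label{eq:ker}
\int|\delta_h^2W_\eps(y)|\,|y|^b\dd y\le Ch^{s+b},\qquad 0\le b\le1.
\end{equation}
Theorem~\ref{th:stab}, with the odd kernel $K=-W_\eps'$, provides a global regular solution $u=u_\eps$ with non increasing $L^2$ norm. Up to a function of time, $g=-W_\eps*u$. Hence
\begin{equation}\label{eq:dg}
\delta_h^2g(t,x)=-\int\delta_h^2W_\eps(y)\,\big(u(t,x-y)-u(t,x)\big)\dd y.
\end{equation}
The constants below are independent of $\eps$.

\emph{1. The bound in $L^\infty$.} The quantity $m=\sup_{0<t\le1}t^{1/3}\nr{u(t)}_\infty$ is finite. Fix $t\le1$ and let $A=1+mt^{-1/3}$. By \eqref{eq:ker} and \eqref{eq:dg}, $\cD_h\le CAh^s$ on $[t/2,t]$. With $\sigma=\min\{t/2,A^{-1/2}h^{1-s/2}\}$, \eqref{eq:up} gives
\[
\delta_h^2U(t)\le Ch\,\big(h/t+\sqrt A\,h^{s/2}\big).
\]
Then \eqref{eq:one} with $h=t^{2/3}$ yields $m\le C+C\sqrt{1+m}$, that is, $m\le C$. For $t>1$ we argue in the same way on $[t-1,t]$.

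\emph{2. The one sided estimate.} We say that $\beta\in[0,s[$ is \emph{admissible} if, for every $t_o>0$, \eqref{eq:ole} holds and
\begin{equation}\label{eq:two}
|u(t,x+y)-u(t,x)|\le C\big(|y|^\beta+|y|/\tau\big)\qquad\text{for }t\ge t_o,\ x\in E(t,t+\tau),\ y\in\R.
\end{equation}
By Step 1, $0$ is admissible. We claim that if $\beta$ is admissible, so is $\beta'=(\beta+s)/2$. Iterating then gives \eqref{eq:ole} for all $\beta<s$.

By \eqref{eq:ker}, \eqref{eq:dg}, \eqref{eq:two} and Step 1, for $h\le1$,
\[
\cD_h\le Ch^s\big(h^\beta+\min\{1,h/\tau\}\big)\qquad\text{on }E(t,t+\tau),\quad t\ge t_o/2.
\]
Use this in \eqref{eq:up}, with $\sigma=\min\{1,t_o/2\}\,h^{1-\beta'}$, along a characteristic ending at $(t,x)$. We get
\[
\delta_h^2U(t,x)\le Ch^{1+\beta'}+Ch^{1+s}\log(e/h)\le Ch^{1+\beta'},
\]
and \eqref{eq:one} gives \eqref{eq:ole} for $\beta'$. Next let $x\in E(t,t+\tau)$. Inequality \eqref{eq:low} with $\sigma=\min\{\tau/2,h^{1-\beta'}\}$ gives
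\[
\int_0^h\big(u(t,x-y)-u(t,x+y)\big)\dd y=-\delta_h^2U(t,x)\le C\big(h^{1+\beta'}+h^2/\tau\big).
\]
By \eqref{eq:ole} for $\beta'$, the integrand is at least $-Ch^{\beta'}$ and is non decreasing up to an error $Ch^{\beta'}$. Hence it is at most $C(h^{\beta'}+h/\tau)$ for $y\le h/2$. Using \eqref{eq:ole} once more, the same quantity bounds the oscillation of $u(t)$ on $[x-h/2,x+h/2]$. This proves \eqref{eq:two} for $\beta'$ and $|y|\le1/2$; for larger $y$ it follows from Step 1.

\emph{3. Compactness.} Fix $\beta\in\,]1/4,1/2[$ and $t\ge t_o$. Let $A\ge1+\nr{u(t)}_\infty$ be a constant for \eqref{eq:ole}. Take $h\le r\le1$ and $a=4Ar^\beta$. Cover $I$ by consecutive intervals of length $h$, and let $n$ be the number of those across which $u(t)$ drops by more than $a$. The rest splits into at most $n+C/r$ intervals of length at most $r$. Adding all the increments,
\[
na\le2A+(n+C/r)\,a/4,\qquad\text{so that}\qquad n\le C/r.
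\]
Averaging over the position of the grid, the set $\{x\in I\colon u(x)-u(x+h)>a\}$ has measure at most $Ch\,a^{-1/\beta}$ for $a\ge4Ah^\beta$. Together with \eqref{eq:ole}, this gives
\[
\int_I|u(t,x+h)-u(t,x)|^2\dd x\le Ch^{2\beta}.
\]
Thus $u_\eps(t)$ is bounded in $H^{\beta_1}_\loc$ for $1/4<\beta_1<\beta$, uniformly for $t\ge t_o$. Also, $\pt_tu_\eps$ is bounded in $L^\infty(0,\infty;H^{-2})$.

A subsequence therefore converges to some $u$ in $H^{1/4}_\loc$, locally uniformly in $t>0$. Along it, $\eta'(u_\eps)\to\eta'(u)$ in $H^{1/4}_\loc$, by interpolation. The terms $W_\eps'*u_\eps$ are bounded in $H^{-1/4}_\loc$ and converge weakly to $\pt_xW*u$. Hence \eqref{eq:ent} and all the bounds pass to the limit. Finally, $u(t)\rightharpoonup u_o$ as $t\to0$ and $\nr{u(t)}_2\le\nr{u_o}_2$, so the datum is attained strongly in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:non}]
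We look for a self similar instability, as in \cite{Vis,ABC}, and reduce the problem to a linear one by a device due to Golovkin \cite{Gol}. If
\begin{equation}\label{eq:lin}
\pt_tz+\pt_x(\bar uz)+\pt_xW*z=0,
\end{equation}
then $\bar u+z$ and $\bar u-z$ both solve \eqref{eq:W}, with the same force
\begin{equation}\label{eq:F}
F=\pt_t\bar u+\tfrac12\pt_x(\bar u^2+z^2)+\pt_xW*\bar u.
\end{equation}
We shall choose $z$ first and then read off $\bar u$ from \eqref{eq:lin}.

\emph{1. Self similar variables.} Put $\vartheta=\log t$, $y=x/t^{1/\alpha}$, and
\[
z=\pt_x\big(t^\Gamma\phi(\vartheta,y)\big),\qquad\bar u=t^{s/\alpha}\,\bar U(\vartheta,y),
\]
with $\Gamma>5/\alpha$ to be chosen. Let $W_0=c_s|y|^{s-1}$, $c_s>0$, be the kernel with symbol $|\xi|^{-s}$, and let $\mu(\xi)=\xi(\hat W(\xi)-|\xi|^{-s})$. Then \eqref{eq:lin} follows from
\begin{equation}\label{eq:P}
P\phi+\bar U\phi_y=0,\qquad P=\pt_\vartheta+\Gamma-\cG+\mathcal R(\vartheta),
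\end{equation}
where
\[
\cG\phi=\frac y\alpha\,\phi_y-W_0*\phi_y,\qquad\mathcal R(\vartheta)=ie^\vartheta\mu(e^{-\vartheta/\alpha}D).
\]
So we need $P\phi$ to be compactly supported and to vanish at the zeros of $\phi_y$.

Let $X=C_b^2(]-\infty,\vartheta_o];H^5(\R))$. All the functions $(\xi\pt_\xi)^j\mu$ are bounded, so $\mathcal R$ has norm $O(e^{\vartheta_o})$ on $X$. The operator $\cG$ generates the strongly continuous semigroup
\[
e^{\sigma\cG}\varphi=\exp\big(-(1-e^{-\sigma})|D|^{-s}\pt_y\big)\big[\varphi(e^{\sigma/\alpha}\cdot)\big],
\]
whose norm on $H^5$ is at most $e^{5\sigma/\alpha}$. Duhamel's formula from $\vartheta=-\infty$ thus gives a right inverse of $\pt_\vartheta+\Gamma-\cG$, bounded on $X$. For $\vartheta_o$ sufficiently negative, a Neumann series gives a right inverse $P^{-1}$ of $P$, which differs from the former by $O(e^{\vartheta_o})$.

\emph{2. A first profile.} Let $\Sigma_0=\exp(-1/(1-y^2))$ on $]-1,1[$, extended by $0$, and $\phi_0=(\Gamma-\cG)^{-1}\Sigma_0$. Then $\Gamma\phi_0'=\Sigma_0'+e_\Gamma/\Gamma$, where
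\[
e_\Gamma=\pt_y\,\Gamma(\Gamma-\cG)^{-1}\cG\Sigma_0\longrightarrow(\cG\Sigma_0)'\qquad\text{in }C^1\text{ as }\Gamma\to\infty.
\]
Moreover $(\cG\Sigma_0)'(\pm1)=-(W_0''*\Sigma_0)(\pm1)<0$, and $\Sigma_0''/\Sigma_0'\to+\infty$ as $y\downarrow-1$. Hence there are $c_1,C_1,d>0$ such that, for all large $\Gamma$, we have $|e_\Gamma'|\le C_1$, $e_\Gamma\le-c_1$ within distance $d$ of $\pm1$, and $\Sigma_0''\ge(2C_1/c_1)\Sigma_0'$ on $]-1,-1+d]$.

It follows that $\phi_0'<0$ on $[-1-d,-1]$ and on $[1-d,1+d]$. At a zero of $\phi_0'$ in $]-1,-1+d]$ we have $\Sigma_0'\ge c_1/\Gamma$, and so $\phi_0''>0$. For $\Gamma$ large, $\phi_0'$ has exactly one zero in $[-1+d,1-d]$, which is simple. Fix such a $\Gamma$. On $J=[-1-d,1+d]$, the function $\phi_0'$ has finitely many zeros $y_1,\dots,y_n$. They are simple and lie in $]-1,1[$, so $\Sigma_0(y_i)>0$.

\emph{3. Correction at the critical points.} Fix a cutoff $\chi$, supported in the interior of $J$ and equal to $1$ near $[-1,1]$. For a function $\psi(\vartheta,y)$ supported in $|y|<1$, set
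\[
\phi=P^{-1}\Sigma_0+\psi-P^{-1}\big((1-\chi)P\psi\big),\qquad\text{so that}\qquad P\phi=\Sigma:=\Sigma_0+\chi P\psi.
\]
Only the non local terms contribute to $(1-\chi)P\psi$, and $W_0$ is smooth away from $0$. Therefore
\begin{equation}\label{eq:rem}
\nr{\phi-\phi_0-\psi}_X\le C\nr{\psi}_{C^2_b(L^1)}+Ce^{\vartheta_o}\big(1+\nr\psi_X\big).
\end{equation}
We take $\psi=\sum_j\big(a_j(\vartheta)\psi_j+b_j(\vartheta)\zeta_j\big)$, with $a,b\in C_b^2$ and profiles as follows.

The $\zeta_j\in C_c^\infty(]-1,1[)$ satisfy $\zeta_j(y_i)=0$ and $\zeta_j'(y_i)=\delta_{ij}$, and have $L^1$ norm at most a small number $\eps_1$.

To define $\psi_j$, choose an open interval $J_j\subset\,]-1,1[$, with $y_j$ as an endpoint, on which $\phi_0'<0$. Let $\varrho_j\ge0$ be smooth, with compact support in $]1,2[$ or in $]-2,-1[$ according to the side on which $J_j$ lies, and with $\int W_0\varrho_j=1$. Let $\tilde\varrho_j\in C_c^\infty(J_j)$ have the same integral as $\varrho_j$. For small $r>0$, define $\psi_j\in C_c^\infty(J_j)$ by
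\[
\psi_j'(y)=-r^{-s}\varrho_j\Big(\frac{y-y_j}r\Big)+r^\alpha\tilde\varrho_j(y).
\]
Then $\psi_j$ vanishes near every $y_i$, and
\[
\nr{\psi_j}_1=O(r^\alpha),\qquad(W_0*\psi_j')(y_i)=-\delta_{ij}+O(r^\alpha).
\]

We require $\phi_y(\vartheta,y_i)=0$ and $\Sigma(\vartheta,y_i)=0$ for all $i$ and $\vartheta$. Since $\psi(\vartheta,y_i)=0$, no derivative of $a$ or $b$ appears in these conditions. By \eqref{eq:rem} they form a linear system in $C_b^2$:
\begin{align*}
b&=O(\eps_1)\,b+O(r^\alpha)\,a+O(e^{\vartheta_o})(1,a,b),\\
a&=\big(\Sigma_0(y_i)\big)_i+O(1)\,b+O(r^\alpha)\,a+O(e^{\vartheta_o})(a,b).
\end{align*}
Here $O(\cdot)$ denotes linear operators of the indicated norm. The constant in $O(\eps_1)$ does not depend on the $\zeta_j$, and only the constants in $O(e^{\vartheta_o})$ depend on $r$. Choose $\eps_1$, then $r$, then $e^{\vartheta_o}$ small. The system has a solution, with $b$ and $a_i-\Sigma_0(y_i)$ as small as we wish. In particular $a_i>0$.

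Consequently $\phi_y=\Phi-r^{-s}\sum_ja_j\varrho_j((y-y_j)/r)$, where $\Phi(\vartheta,\cdot)$ is uniformly close to $\phi_0'$ in $C^1(J)$ and vanishes at the $y_i$. So $\Phi$ has the sign of $\phi_0'$ on $J$. The subtracted terms are non negative and are supported where $\phi_0'<0$. Hence
\[
|\phi_y|\ge C^{-1}\operatorname{dist}(y,\{y_1,\dots,y_n\})\qquad\text{on }J,\text{ for all }\vartheta\le\vartheta_o.
\]

\emph{4. Conclusion.} Define $\bar U=-\Sigma/\phi_y$ on $J$ and $\bar U=0$ elsewhere. Both $\Sigma$ and $\phi_y$ belong to $C^1_b$ in $\vartheta$ with values in $C^3(J)$, and both vanish at the $y_i$. Thus $\bar U\in C_b^1(]-\infty,\vartheta_o];C^2)$ has compact support, and \eqref{eq:P} holds.

Let $T=e^{\vartheta_o}$ and $\ell=t^{1/\alpha}$. The functions $\bar u\pm z$ are distinct and of class $C^1$ for $t>0$, hence they satisfy \eqref{eq:ent} with equality. They tend to $0$ in $L^2\cap L^\infty$ as $t\to0$.

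It remains to bound \eqref{eq:F}. By scaling, $\pt_t\bar u$ and $\pt_x(\bar u^2)$ are $O(\ell^s/t)$ in $W^{1,1}$, and $\pt_x(z^2)$ is smaller because $\Gamma>5/\alpha$. Since $W'$ is odd and $|W'(x)|\le C|x|^{s-2}$,
\[
\nr{\pt_xW*\bar u}_{W^{1,1}}\le C\ell^s\int|x|^{s-2}\min\{1,|x|/\ell\}\dd x=C\ell^s/t.
\]
Finally, $\ell^s/t=t^{s/\alpha-1}$ is bounded, because $s\ge\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{th:tv}}\label{sec:tv}

Replace $K$ by $K_\eps=K*\rho_\eps$, where $\rho_\eps$ is a compactly supported mollifier. These kernels satisfy \textbf{(K)} with a constant $Ck$, and the corresponding solutions are regular. By \eqref{eq:stab}, they converge in $L^1_\loc$, at every time, to the solution with kernel $K$. The left hand sides in \eqref{eq:tv} are lower semicontinuous. So we may assume that $u$ is regular, provided the constants do not depend on $\eps$.

By Theorem~\ref{th:stab}, $\nr{u(t)}_2\le C$ and $\nr{u(t)}_\infty\le Ct^{-1/3}$. Hence characteristics travel a distance at most $C$ during $]0,T]$.

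Let $w$ be the pointwise derivative of $u(t)$, defined almost everywhere. By semiconcavity, the positive part of the measure $\pt_xu(t)$ is $w^+\dd x$. Let $\Lambda_h(y)=h^{-1}(1-|y|/h)^+$, so that $\delta_h^2\varphi=h^2\Lambda_h*\varphi''$. Taking suprema over $0<h\le1$, define
\[
\cM=\sup\Lambda_h*|\pt_xu|,\quad
\cM^+=\sup\Lambda_h*w^+,\quad
\cS=\sup\frac{-\delta_h^2U}{h^2},\quad
\cN=\sup|\Lambda_h*\pt_xG|.
\]
Then
\begin{equation}\label{eq:MM}
\cM\le2\cM^++\cS,\qquad|\pt_xG|\le\cN,\qquad\cD_h\le h^2\cN.
\end{equation}
The two quantities to be estimated are
\[
V(t)=1+\nr{u(t)}_\infty+\sup_I\tv(u(t);I),\qquad
n(t,t^*)=\sup_I\int_{I\cap E(t,t^*)}\cN(t,x)\dd x.
\]

\begin{lemma}\label{le:cz}
For $\lambda\ge V(t)$, we have $\displaystyle\int_{I\cap\{\cM\le\lambda\}}\cN(t,x)^2\dd x\le C\lambda V(t)$.
\end{lemma}

\begin{proof}
We use a Calder\'on--Zygmund decomposition \cite[Chapters~I and~II]{St}. Write $V=V(t)$, and let $M$ be the Hardy--Littlewood maximal operator. Let $\chi$ be a cutoff equal to $1$ within distance $2$ of $I$, and let $\mu=\pt_x(\chi u)$, a measure of mass at most $CV$. Within distance $1$ of $I$,
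\[
|\pt_xG-K_\eps*\mu|=|K_\eps'*((1-\chi)u)|\le C\nr u_2\le C.
\]
Also $M\mu\le C(\cM+V)$ on $I$. So, for a suitable $C_0$, the open set $O=\{M\mu>C_0\lambda\}$ does not meet $I\cap\{\cM\le\lambda\}$, and $|O|\le CV/\lambda$. It suffices to bound $\sup_h|k_h*\mu|$ in $L^2(\R\setminus O)$ by $C\sqrt{\lambda V}$, where $k_h=K_\eps*\Lambda_h$.

Split $O$ into Whitney intervals $Q_j$, with $2|Q_j|\le\operatorname{dist}(Q_j,\R\setminus O)\le C|Q_j|$. Then $|\mu|(Q_j)\le C\lambda|Q_j|$, and outside $O$ the measure $\mu$ has a density bounded by $C\lambda$. Replacing $\mu$ by its mean on each $Q_j$, we get $\mu=\mu_0+\sum_j\mu_j$. Here $\nr{\mu_0}_2^2\le C\lambda V$, while $\mu_j$ is carried by $Q_j$, has zero mean and has mass at most $C\lambda|Q_j|$. The first term is dealt with by
\[
\Big\|\sup_h|k_h*\mu_0|\Big\|_2\le C\nr{M(K_\eps*\mu_0)}_2\le C\sqrt{\lambda V}.
\]

By \textbf{(K)}, $\nr{k_h'}_2\le Ch^{-3/2}$, and $|k_h'(y)|\le Cy^{-2}$ for $|y|\ge2h$. Distinguishing $|y|\le4h$ from $|y|\ge4h$, we find, uniformly in $h$,
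\[
|k_h(y)-k_h(y')|\le C|y-y'|^{1/2}|y|^{-3/2}\qquad\text{for }|y-y'|\le|y|/2.
\]
Therefore, for $x\notin O$,
\[
\sup_h\sum_j|k_h*\mu_j(x)|\le C\lambda\,\mathcal I(x),\qquad
\mathcal I(x)=\sum_j\Big(\frac{|Q_j|}{|Q_j|+\operatorname{dist}(x,Q_j)}\Big)^{3/2}.
\]
For $\varphi\ge0$,
\[
\int\mathcal I\varphi\le C\sum_j|Q_j|\inf_{Q_j}M\varphi\le C\int_OM\varphi\le C|O|^{1/2}\nr\varphi_2.
\]
Thus $\nr{\lambda\mathcal I}_2^2\le C\lambda^2|O|\le C\lambda V$.
\end{proof}

The next two lemmas bound expansion and compression in terms of $n$. Let $x$ be a point of differentiability of $u(t,\cdot-)$. Denote by $(\gamma_x,p_x)$ the solution to the system in Proposition~\ref{pr:LO} with values $(x,u(t,x-))$ at time $t$. Its derivative $(J,\pi)$ with respect to $x$ solves
\begin{equation}\label{eq:jac}
\dot J=f''(p_x)\,\pi,\qquad\dot\pi=\pt_xG(\cdot,\gamma_x)\,J,\qquad J(t)=1,\quad\pi(t)=w(t,x).
\end{equation}
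We shall use that a non decreasing map $\Phi$ on a set $A\subset\R$ satisfies $\int_A(\varphi\circ\Phi)\,\Phi'\le\int_{\Phi(A)}\varphi$ for $\varphi\ge0$.

\begin{lemma}\label{le:exp}
For $0<\sigma\le t/2$, we have $\displaystyle\int_I\Big(w(t,x)-\frac c\sigma\Big)^+\dd x\le C\int_{t-\sigma}^tn(t',t)\dd t'$.
\end{lemma}

\begin{proof}
For $t'<t$, the map $x\mapsto\gamma_x(t')$ is non decreasing. It sends $I$ into the intersection of $E(t',t)$ with an interval of length $C$. Hence $J(t')\ge0$ and
\[
\int_I\cN(t',\gamma_x(t'))\,J(t')\dd x\le C\,n(t',t).
\]
If $w(t,x)>c/\sigma+\int_{t-\sigma}^t\cN J\dd t'$, then \eqref{eq:jac} gives $\pi>c/\sigma$ and $\dot J>1/\sigma$ on $[t-\sigma,t]$. This forces $J(t-\sigma)<0$, which is impossible. Integrating the opposite inequality over $I$ proves the lemma.
\end{proof}

\begin{lemma}\label{le:com}
Let $\nu=4c^2$ and $0<\nu\sigma<t^*-t$. Then
\[
\big|\{x\in I\cap E(t,t^*)\colon\cS(t,x)>2c/\sigma\}\big|\le C\sigma\int_t^{t+\nu\sigma}n(t',t^*)\dd t'.
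\]
\end{lemma}

\begin{proof}
For $x\in E(t,t^*)$, the curve $\gamma_x$ is a characteristic on $]0,t^*]$. For $t<t'<t^*$, the map $x\mapsto\gamma_x(t')$ is therefore increasing from $E(t,t^*)$ into $E(t',t^*)$. So $J\ge0$ on $[t,t^*[$ for a.e.\ $x\in E(t,t^*)$, and
\[
\int_{I\cap E(t,t^*)}\cN(t',\gamma_x(t'))\,J(t')\dd x\le C\,n(t',t^*).
\]
By Chebyshev's inequality, it is enough to show that $\cS(t,x)>2c/\sigma$ implies
\begin{equation}\label{eq:NJ}
\int_t^{t+\nu\sigma}\cN J\dd t'\ge\frac1{4c\sigma}.
\end{equation}
By \eqref{eq:low} and \eqref{eq:MM}, $\int_t^{t+\sigma}\cN\dd t'\ge c/\sigma$. This gives \eqref{eq:NJ} if $J\ge1/2$ on $[t,t+\sigma]$.

Otherwise $\dot J\le-1/(2\sigma)$ at some time in $[t,t+\sigma]$, and there $\pi\le-1/(2c\sigma)$. If \eqref{eq:NJ} failed, \eqref{eq:jac} would give $\pi<-1/(4c\sigma)$, and hence $\dot J<-1/(\nu\sigma)$, on all of $[t,t+\nu\sigma]$. Then $J(t+\nu\sigma)<0$, a contradiction.
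\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tv}]
Set
\[
\bV=1+\sup_{0<t\le T}tV(t),\qquad
\bY=\sup\big\{\sqrt{t(t^*-t)}\;n(t,t^*)\colon0<t<t^*\le\min\{2t,T\}\big\}.
\]
For fixed $\eps$, $\cN$ is bounded, so $\bY$ is finite. Lemma~\ref{le:exp} gives
\begin{equation}\label{eq:pos}
\int_I\Big(w(t,x)-\frac c\sigma\Big)^+\dd x\le C\bY\sqrt{\sigma/t}\qquad\text{for }0<\sigma\le t/2.
\end{equation}
Now $\tv(u;I)\le2\int_Iw^++2\nr u_\infty$. Choosing $\sigma=\theta t$, we deduce that $\bV$ is finite and
\begin{equation}\label{eq:V}
\bV\le C/\theta+C\sqrt\theta\,\bY\qquad\text{for all }\theta\in\,]0,1/2].
\end{equation}

We claim that $\bY\le C\bV$. Fix $t,t^*$ as in the definition of $\bY$, put $\tau=t^*-t$, and let $\sigma\le\tau/(2\nu)$. By \eqref{eq:pos} and the weak type inequality for the maximal function,
\[
\big|\{x\in I\colon\cM^+>2c/\sigma\}\big|\le C\sigma\bY\sqrt{\sigma/t}.
\]
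By Lemma~\ref{le:com},
\[
\big|\{x\in I\cap E(t,t^*)\colon\cS>2c/\sigma\}\big|\le C\sigma^2\bY/\sqrt{t\tau}\le C\sigma\bY\sqrt{\sigma/t}.
\]
In view of \eqref{eq:MM}, with $\lambda=6c/\sigma$,
\begin{equation}\label{eq:dist}
\big|\{x\in I\cap E(t,t^*)\colon\cM>\lambda\}\big|\le C\bY\,t^{-1/2}\lambda^{-3/2}\qquad\text{for }\lambda\ge12c\nu/\tau.
\end{equation}
Let $\lambda_j=2^j\cdot12c\nu\bV/\tau$, and note that $\lambda_0\ge\bV/t\ge V(t)$. Split $I\cap E(t,t^*)$ into the set $\{\cM\le\lambda_0\}$ and the sets $\{\lambda_j<\cM\le\lambda_{j+1}\}$, $j\ge0$. On each of them use the Cauchy--Schwarz inequality, Lemma~\ref{le:cz} and \eqref{eq:dist}:
\begin{align*}
n(t,t^*)&\le C\sqrt{\lambda_0\bV/t}+C\sum_{j\ge0}\sqrt{\lambda_j\bV/t}\;\sqrt{\bY\,t^{-1/2}\lambda_j^{-3/2}}\\
&\le\frac{C\bV}{\sqrt{t\tau}}+C\sqrt{\bV\bY}\;t^{-3/4}\tau^{1/4}.
\end{align*}
Multiply by $\sqrt{t\tau}$ and recall that $\tau\le t\le T$. We obtain $\bY\le C\bV+C\sqrt{\bV\bY}$, which proves the claim.

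Inserting $\bY\le C\bV$ in \eqref{eq:V} and taking $\theta$ small, we get $\bV\le C$ and $\bY\le C$. The first bound is the first inequality in \eqref{eq:tv}. The second inequality is \eqref{eq:pos} with $\sigma=c/\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{th:stab}}\label{sec:stab}

The proof rests on two lemmas. The first treats a prescribed source.

\begin{lemma}\label{le:given}
Assume \textbf{(H1)} or \textbf{(H2)}. For $u_o\in L^2$ and $G\in L^\infty(0,T;L^2)$ there is a unique entropy solution to $\pt_tu+\dv f(u)=G$ with datum $u_o$. It satisfies
\begin{equation}\label{eq:L2}
\nr{u(t)}_2\le\nr{u_o}_2+\int_0^t\nr G_2,\qquad
\nr{u(t)}_2^2\le\nr{u_o}_2^2+2\int_0^t\!\!\int uG,
\end{equation}
and, under \textbf{(H2)}, $\nr{u(t)}_\infty\le Ct^{-1/3}$. If $v$ corresponds to $v_o$ and $\tilde G$, then
\begin{equation}\label{eq:wei}
\nr{(u-v)(t)}_\omega\le\nr{u_o-v_o}_\omega+\int_0^t\big(L\nr{u-v}_\omega+\|G-\tilde G\|_\omega\big)\dd t',
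\end{equation}
with $L(t)=Ct^{-1/3}$. The constants depend only on $N$, $T$, the bounds for $f$, and the norms of data and sources.
\end{lemma}

\begin{proof}
We may suppose $f(0)=0$, so that $|f(u)|\le C(|u|+u^2)$ and $f(u)$ is locally integrable. Kru\v zkov's doubling of variables \cite{Kru} gives, for any two entropy solutions,
\begin{equation}\label{eq:kato}
\pt_t|u-v|+\dv\big(\operatorname{sign}(u-v)(f(u)-f(v))\big)\le|G-\tilde G|.
\end{equation}
Under \textbf{(H1)}, testing with $\omega$ gives \eqref{eq:wei}, because $|\nabla\omega|\le N\omega$. Under \textbf{(H2)}, testing with a cutoff at scale $R\ge1$ gives
\[
\int_{-R}^R|u-v|(t)\le\int_{-2R}^{2R}|u_o-v_o|+\int_0^t\!\!\int_{-2R}^{2R}|G-\tilde G|+\frac C{\sqrt R}.
\]
In both cases solutions are unique.

Now approximate $u_o$ in $L^2$, and $G$ in $L^1(0,T;L^2)$, by smooth compactly supported functions, keeping the sources bounded in $L^\infty(0,T;L^2)$. The corresponding Kru\v zkov solutions satisfy \eqref{eq:L2}. By the estimates just obtained, they form a Cauchy sequence in $C([0,T];L^1_\loc)$.

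Under \textbf{(H2)} they are regular, and $\cD_h\le\sqrt{2h}\nr G_2$. With $\sigma=\min\{t/2,h^{3/4}\}$, \eqref{eq:up} gives $\delta_h^2U(t)\le Ch(h/t+h^{1/4})$. Then \eqref{eq:one} with $h=\min\{1,t^{2/3}\}$ gives $\nr{u(t)}_\infty\le Ct^{-1/3}$.

The limit is therefore an entropy solution with the stated bounds. Finally, under \textbf{(H2)} we now know that $|f(u)-f(v)|\le Ct^{-1/3}|u-v|$, so \eqref{eq:wei} follows from \eqref{eq:kato} in this case too.
\end{proof}

\begin{lemma}\label{le:log}
Assume \textbf{(K)}. There is $\kappa=\kappa(N,k)$ such that, whenever $\nr w_2\le B$,
\[
\nr{K*w}_\omega\le\kappa\,\Psi(\nr w_\omega),\qquad\Psi(y)=y\log(e+B/y).
\]
\end{lemma}

\begin{proof}
Write $\nr{K*w}_\omega=\int w\psi$, where $\psi=\check K*\varphi$, $\check K$ is the reflected kernel and $|\varphi|\le\omega$. Let $A_j=\{2^j\le1+|x|<2^{j+1}\}$ for $j\ge0$, and $\omega_j=2^{-3Nj/4}$.

The part of $\varphi$ lying outside $A_{j-1}\cup A_j\cup A_{j+1}$ contributes to $|\psi(x)|$, for $x\in A_j$, at most
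\[
C\int\frac{\omega(y)\dd y}{(1+|x|+|y|)^N}\le C\omega_j.
\]
To the remaining part we apply the Calder\'on--Zygmund theorem: convolution with $\check K$ has norm at most $Cp$ on $L^p$, for $p\ge2$ \cite[Chapter~II]{St}. Hence $\nr{\psi/\omega}_{L^p(A_j)}\le C_1p\,|A_j|^{1/p}$. With $\lambda=eC_1p$,
\[
\int_{\{|\psi|>\lambda\omega\}}\psi^2\le C\sum_j\omega_j^2\,\lambda^{2-p}(C_1p)^p|A_j|\le Cp^2e^{-p},
\]
because $\sum_j\omega_j^2|A_j|<\infty$. It follows that $\nr{K*w}_\omega\le Cp\,\big(\nr w_\omega+e^{-p/2}B\big)$. Take $p=2\log(e+B/\nr w_\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stab}]
By uniqueness in Lemma~\ref{le:given}, the bounds of that lemma apply to every entropy solution of \eqref{eq:main}. Gronwall's lemma then gives the bound in $L^2$, and the bound in $L^\infty$ follows. If $K$ is odd, then $\int u\,(K*u)=0$, and \eqref{eq:L2} gives $\nr{u(t)}_2\le\nr{u_o}_2$ for $F=0$.

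Let $d$ be the quantity in parentheses in \eqref{eq:stab}, let $B\ge1$ bound $\nr{u-v}_2$ on $[0,T]$, and put $y=\nr{u-v}_\omega$. By \eqref{eq:wei} and Lemma~\ref{le:log},
\begin{equation}\label{eq:osg}
y(t)\le Y(t):=d+\int_0^t\big(Ly+\kappa\Psi(y)\big)\dd t'.
\end{equation}
Suppose $d>0$. Since $\Psi$ is increasing, $H=\log(e+B/Y)$ satisfies $H'\ge-Y'/Y\ge-L-\kappa H$. Therefore
\[
H(t)\ge e^{-\kappa t}\log(B/d)-\int_0^TL.
\]
As $y\le CB$, we have $y/B\le C/(e+B/y)\le Ce^{-H}$. This is \eqref{eq:stab}. If $d=0$, then \eqref{eq:osg} holds with any positive number in place of $d$, so $y=0$. In particular, entropy solutions are unique.

For existence, set $u^0=0$ and let $u^{j+1}$ be the solution given by Lemma~\ref{le:given} with source $K*u^j+F$. By induction, all the $u^j$ satisfy the $L^2$ bound of the theorem, so the constants in that lemma do not depend on $j$. The functions $y_j(t)=\sup_{i,l\ge j}\|u^i(t)-u^l(t)\|_\omega$ decrease with $j$, and
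\[
y_{j+1}(t)\le\int_0^t\big(Ly_j+\kappa\Psi(y_j)\big)\dd t'.
\]
Their limit satisfies \eqref{eq:osg} with $d=0$, hence it vanishes. By dominated convergence in the last inequality, $y_j\to0$ uniformly on $[0,T]$. So $u^j$ converges to some $u$ in the norm $\nr\cdot_\omega$, uniformly in time. By Lemma~\ref{le:log}, $K*u^j\to K*u$ in the same sense. Passing to the limit in \eqref{eq:ent} shows that $u$ is an entropy solution to \eqref{eq:main}.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.} 196 (2022), 415--455.

\bibitem{BH} J.~Biello and J.~K. Hunter. Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities. \emph{Comm. Pure Appl. Math.} 63 (2010), 303--336.

\bibitem{BN} A.~Bressan and K.~T. Nguyen. Global existence of weak solutions for the Burgers--Hilbert equation. \emph{SIAM J. Math. Anal.} 46 (2014), 2884--2904.

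\bibitem{BZ} A.~Bressan and T.~Zhang. Piecewise smooth solutions to the Burgers--Hilbert equation. \emph{Commun. Math. Sci.} 15 (2017), 165--184.

\bibitem{CS} P.~Cannarsa and C.~Sinestrari. \emph{Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}. Birkh\"auser, 2004.

\bibitem{CMR} R.~M. Colombo, M.~Mercier and M.~D. Rosini. Stability and total variation estimates on general scalar balance laws. \emph{Commun. Math. Sci.} 7 (2009), 37--65.

\bibitem{Daf} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed. Springer, 2016.

\bibitem{EW} M.~Ehrnstr\"om and E.~Wahl\'en. On Whitham's conjecture of a highest cusped wave for a nonlocal dispersive equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019), 1603--1637.

\bibitem{FN} E.~Ftaka and K.~T. Nguyen. On scalar nonlinear balance laws with singular nonlocal sources. arXiv:2605.17422, 2026.

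\bibitem{Gol} K.~K. Golovkin. Nonuniqueness of the solutions of certain boundary problems for the equations of hydromechanics. \emph{USSR Comput. Math. Math. Phys.} 4 (1964).

\bibitem{Hur} V.~M. Hur. Wave breaking in the Whitham equation. \emph{Adv. Math.} 317 (2017), 410--437.

\bibitem{KV} S.~G. Krupa and A.~F. Vasseur. Stability and uniqueness for piecewise smooth solutions to a nonlocal scalar conservation law with applications to Burgers--Hilbert equation. \emph{SIAM J. Math. Anal.} 52 (2020), 2491--2530.

\bibitem{Kru} S.~N. Kru\v zkov. First order quasilinear equations in several independent variables. \emph{Mat. Sb.} 81 (1970), 228--255.

\bibitem{LPS} F.~Linares, D.~Pilod and J.-C. Saut. Dispersive perturbations of Burgers and hyperbolic equations I: local theory. \emph{SIAM J. Math. Anal.} 46 (2014), 1505--1537.

\bibitem{MX} O.~I.~H. Maehlen and J.~Xue. One-sided H\"older regularity of global weak solutions of negative order dispersive equations. \emph{J. Differential Equations} 364 (2023).

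\bibitem{Mat} J.~N. Mather. Action minimizing invariant measures for positive definite Lagrangian systems. \emph{Math. Z.} 207 (1991), 169--207.

\bibitem{St} E.~M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{Vis} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I. arXiv:1805.09426, 2018.

\bibitem{Whi} G.~B. Whitham. Variational methods and applications to water waves. \emph{Proc. Roy. Soc. London Ser. A} 299 (1967), 6--25.

\bibitem{Yud} V.~I. Yudovich. Non-stationary flow of an ideal incompressible liquid. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963), 1032--1066.

\end{thebibliography}}

\end{document}
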